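\documentclass[12pt]{amsart}
\usepackage[a4paper,scale=.78,centering]{geometry}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{ancona}{Ancona's theorem}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\defin}[1]{\textbf{#1}}
\DeclareMathOperator{\tr}{tr}

\title[Prolific skeletons and Dynkin's problem]{Prolific skeletons and Dynkin's problem:\\ solutions of $\Delta u=\psi(u)$ in Lipschitz domains are $\sigma$-moderate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A nonnegative solution of $\Delta u=\psi(u)$ is moderate if it lies below a harmonic function, and $\sigma$-moderate if it is an increasing limit of moderate solutions. Dynkin asked whether every solution is $\sigma$-moderate. Mselati, Dynkin and Marcus proved that this is so for $\psi(s)=s^q$ in smooth domains.

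We give a positive answer in every bounded Lipschitz domain, whenever $\psi(s)/s$ is nondecreasing and $\psi(s)/s^q$ is eventually nondecreasing for some $q>1$. Neither convexity nor a doubling condition is needed. It follows that solutions are determined by their fine trace.

In the proof, a solution is compared with its moderate minorants along a diffusion that resembles the first infinite line of descent of a supercritical tree, and the endpoint of this line supplies the boundary data of a large moderate minorant.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Motivation}
This paper concerns the nonnegative solutions of
\begin{equation}\label{pde}
\Delta u=\psi(u)\quad\text{in } D,
\end{equation}
with no boundary condition imposed. Our method has an analogue in branching processes, which is easiest to see on a tree.

Take a locally finite plane tree, write $xi$ for the $i$-th child of $x$, and keep each edge independently with probability $p$. A vertex is \defin{prolific} if an infinite line of descent made of kept edges starts from it. The probability $u(x)$ that $x$ is prolific solves the nonlinear equation
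\[
1-u(x)=\prod_i\big(1-p\,u(xi)\big).
\]
When the root is prolific, its infinite lines of descent form the prolific skeleton, and the plane order singles out a first line. This line is a Markov chain, which steps from $x$ to $xi$ with probability
\[
\frac{p\,u(xi)}{u(x)}\prod_{j<i}\big(1-p\,u(xj)\big).
\]
The product is the probability that nothing prolific is attached to the left of the step. Thus the first line is the Doob transform, by $u$, of a linear evolution killed at a rate that is determined by $u$ itself. Its law is a good test measure. This is the idea behind the proof in \cite{BPP} of the theorem of Lyons \cite{Ly} that $u$ is comparable to a capacity.

Lambert and Uribe Bravo \cite{LUB} carry the skeleton decomposition over to totally ordered continuum trees. They isolate the first infinite line of descent, and they rebuild a supercritical splitting tree from a tree with a single infinite line by grafting further prolific trees to its right at a constant rate. Our setting resembles a spatial version of this picture. A solution $u$ of \eqref{pde} replaces the survival probability, the first line becomes a diffusion running to $\partial D$, and $\psi(u)/u$ plays the part of the grafting rate. Our objective is to show, by following this line, that $u$ can be approximated from below by solutions whose boundary values are finite measures.

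\subsection{Preliminaries}
Throughout, $D$ is a bounded Lipschitz domain in $\R^d$ with $d\geq2$, and $\delta(x)$ is the distance from $x$ to $\partial D$. We fix a point $o\in D$ and smooth domains $D_n\Subset D$ increasing to $D$.

\subsubsection{Solutions and subsolutions}
Set $\varphi(s)=\psi(s)/s$ and $\varphi(0)=\varphi(0+)$. We assume the following superlinearity condition.
\begin{description}
\item[Hypothesis (S)] The function $\psi:[0,\infty)\to[0,\infty)$ is locally Lipschitz, $\psi(0)=0$, and $\varphi$ is nondecreasing. There are $q>1$ and $s_0>0$ such that $\psi(s_0)>0$ and $\psi(s)/s^q$ is nondecreasing on $[s_0,\infty)$.
\end{description}
Distinguishing the cases $\gamma s\geq s_0$ and $\gamma s<s_0$, we get
\begin{equation}\label{scaling}
\psi(\gamma s)\leq\psi(s_0)+\gamma^q\psi(s)\qquad(0\leq\gamma\leq1,\ s\geq0).
\end{equation}

A \defin{solution} is a nonnegative $C^2$ function satisfying \eqref{pde}. It is either positive or identically zero. A \defin{subsolution} is a continuous $w\geq0$ with $\Delta w\geq\psi(w)$ in the sense of distributions. The maximum of two subsolutions is a subsolution. If a subsolution $w$ lies below a solution, then the solutions in $D_n$ with boundary values $w$ increase to a solution $[w]\geq w$. By the comparison principle, $[w]$ lies below every solution and every harmonic function that dominates $w$. We will also use Kato's inequality $\Delta F_+\geq\one_{\{F>0\}}\Delta F$.

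\subsubsection{Schr\"odinger operators in Lipschitz domains}
There is $\kappa\in(0,1)$ such that, for every $\xi\in\partial D$ and every small $r$, we can choose a point $\xi_r\in D$ with
\[
|\xi_r-\xi|<r\qquad\text{and}\qquad\delta(\xi_r)\geq\kappa r.
\]
Let $Q(\xi,r)$ be the closed ball with center $\xi_r$ and radius $\delta(\xi_r)/2$. Here and below, ``small'' means below a threshold that does not depend on the boundary point.

Fix $a>0$. A \defin{potential} is a locally H\"older function $W$ on $D$ with $0\leq W\leq a\delta^{-2}$. We call $k$ \defin{$W$-harmonic} if $\Delta k=Wk$. Let $G^W$ be the Green function of $-\Delta+W$ in $D$, and $G=G^0$. The letters $c$ and $C$ denote positive constants depending only on $D$, $a$ and $\psi$, which may change from line to line. We write $f\asymp g$ if $cg\leq f\leq Cg$.

Two points with $|x-y|\leq R(\delta(x)\wedge\delta(y))$ are joined by a Harnack chain of length bounded in terms of $R$, whose balls have size and distance to $\partial D$ comparable to $\delta(x)$. A positive $W$-harmonic function therefore takes comparable values at $x$ and $y$. We refer to this as Harnack's inequality. Together with the exterior cone condition, it gives the following standard bounds, for some $\alpha>0$:
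\begin{align}
G^W(x,y)\leq G(x,y)&\leq C\delta(y)^{2-d}\Big(\frac{\delta(x)\wedge\delta(y)}{|x-y|}\Big)^{\alpha}
&&\text{if }|x-y|\geq\delta(y)/2,\label{G1}\\
G^W(x,y)&\geq c_R\,\delta(y)^{2-d}&&\text{if }|x-y|\leq R(\delta(x)\wedge\delta(y)),\label{G2}\\
\int_{D\cap B(x,R\delta(x))}G(x,y)\,dy&\leq C_R\,\delta(x)^2.&&\label{G3}
\end{align}
The one deep result that we quote is the following. It is proved in \cite{An}; see also \cite{An2} and \cite{AM}.

\begin{ancona}
There is $M\geq2$ such that the following holds for every potential $W$.
\begin{enumerate}
\item Let $\xi\in\partial D$ and let $r$ be small. If $k_1,k_2$ are positive and $W$-harmonic in $D\cap B(\xi,Mr)$ and vanish continuously on $\partial D\cap B(\xi,Mr)$, then $(k_1/k_2)(x)\asymp(k_1/k_2)(y)$ for all $x,y\in D\cap B(\xi,r)$.
\item For $\xi\in\partial D$, the limit $K^W(x,\xi)=\lim_{y\to\xi}G^W(x,y)/G^W(o,y)$ exists and is jointly continuous. As a function of $x$, it is positive, $W$-harmonic and vanishes continuously on $\partial D\setminus\{\xi\}$. Every positive $W$-harmonic function $k$ on $D$ equals $\int K^W(\cdot,\xi)\,\nu(d\xi)$ for a unique finite measure $\nu$ on $\partial D$.
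\end{enumerate}
\end{ancona}
We call $\nu$ the \defin{Martin measure} of $k$, and we write $K=K^0$.

\subsubsection{The first line of a positive function}
We use Doob transforms as in \cite{Do}. Let $X$ be the canonical process, $\tau_n$ its exit time from $D_n$ and $\zeta=\lim\tau_n$. Under $\p_x$, it is a Brownian motion with generator $\Delta$ started at $x$. If $k$ is positive and $W$-harmonic, define the law $\p^k_x$ of $(X_t,t<\zeta)$ by
\[
d\p^k_x=\frac{k(X_{\tau_n})}{k(x)}\exp\Big(-\int_0^{\tau_n}W(X_t)\,dt\Big)\,d\p_x\quad\text{on }\mathcal F_{\tau_n}.
\]
We call this diffusion the \defin{first line} of $k$. Its generator sends $f/k$ to $(\Delta f-Wf)/k$. In particular, if $f\geq0$ and $\Delta f\leq Wf$, then $(f/k)(X_t)$ is a nonnegative local supermartingale, so that it has a finite limit as $t\uparrow\zeta$.

Write $\p^{W,\xi}_x$ for the law of the first line of $K^W(\cdot,\xi)$. If $k$ has Martin measure $\nu$, then
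\begin{equation}\label{mixture}
k(x)\,\p^k_x=\int K^W(x,\xi)\,\p^{W,\xi}_x\,\nu(d\xi).
\end{equation}
A random variable is \defin{invariant} if it does not change when an initial piece of the path is deleted. If $Z$ is bounded and invariant, then $x\mapsto k(x)\E^k_x(Z)$ is $W$-harmonic, and L\'evy's zero-one law gives
\begin{equation}\label{levy}
\E^k_{X_{\tau_n}}(Z)\to Z\quad\text{almost surely.}
\end{equation}
By the strong maximum principle, invariant null events do not depend on the starting point.

A positive solution $u$ is $\varphi(u)$-harmonic. When $\psi(s)=s^2$, the skeleton that $u$ defines in super-Brownian motion is a diffusion with law $\p^u$ which splits in two at rate $u$; see \cite{EO}, \cite{EP} and \cite{SV}. This explains our terminology. No superprocess is used in the proofs, so $\psi$ need not be a branching mechanism.

\subsection{Statement of the results}
\begin{definition}
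A solution is \defin{moderate} if it lies below a harmonic function on $D$. It is \defin{$\sigma$-moderate} if it is the limit of a nondecreasing sequence of moderate solutions.
\end{definition}

\begin{theorem}\label{main}
Let $D$ be a bounded Lipschitz domain and let $\psi$ satisfy Hypothesis \textup{(S)}. Then every solution of \eqref{pde} is $\sigma$-moderate.
\end{theorem}

Hypothesis (S) holds for the powers $s^q$ with $q>1$ and their finite sums, for $e^s-1$ and for $\sinh s$. It also holds for every critical or subcritical branching mechanism that is regularly varying at infinity with index greater than $1$.

Theorem \ref{main} implies that a solution is determined by its boundary behavior. If $z$ is moderate, its least harmonic majorant is $z+G\psi(z)$, where $Gf=\int G(\cdot,y)f(y)\,dy$. We write $\tr z$ for the Martin measure of this majorant. Note that $z\leq z'$ implies $\tr z\leq\tr z'$.

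\begin{definition}
For a positive solution $u$, set
\[
\beta_u(\xi)=\E^{0,\xi}_o\Big(\exp\Big(-\int_0^\zeta\varphi(u(X_t))\,dt\Big)\Big)
\qquad\text{and}\qquad\Gamma_u=\{\xi\in\partial D:\beta_u(\xi)=0\}.
\]
For Borel sets $B\subset\partial D\setminus\Gamma_u$, let $m_u(B)$ be the supremum of $(\tr z)(B)$ over the moderate solutions $z\leq u$. The pair $(\Gamma_u,m_u)$ is the \defin{fine trace} of $u$.
\end{definition}
This is the fine trace of Dynkin and Kuznetsov \cite{DK}. They use $\psi'$ in place of $\varphi$, which makes no difference for the convex doubling functions that they consider.

\begin{corollary}\label{trace}
Under the assumptions of Theorem \ref{main}, $m_u$ is a $\sigma$-finite measure. Two positive solutions satisfy $u\leq u'$ if and only if $\Gamma_u\subset\Gamma_{u'}$ and $m_u\leq m_{u'}$ on $\partial D\setminus\Gamma_{u'}$. In particular, a positive solution is determined by its fine trace.
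\end{corollary}

\begin{corollary}\label{isolated}
Under the same assumptions, let $\xi$ be any point of $\partial D$. The solutions that vanish continuously on $\partial D\setminus\{\xi\}$ are totally ordered, and at most one of them is not moderate.
\end{corollary}

Let us place these results in context. For $\psi(s)=s^q$ in a smooth domain and $q<(d+1)/(d-1)$, solutions are classified by a closed set of blow-up points and a Radon measure on its complement. This is due to Le Gall \cite{LG97} for $q=d=2$ and to Marcus and V\'eron \cite{MV98} in general. For larger $q$, these data no longer determine the solution. The fine trace was introduced in \cite{Ku} and \cite{DK} to repair this, and was shown there to classify the $\sigma$-moderate solutions. Whether there are any other solutions is the problem posed in the Epilogue of Dynkin's book \cite{Dy02}, which deals with a general class of convex $\psi$.

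The answer is known for powers in smooth domains. It was obtained by Mselati \cite{Ms} for $q=2$, by Dynkin \cite{Dy04} for $1<q\leq2$, and by Marcus \cite{Ma} for all $q$ in $C^2$ domains. These proofs rely on estimates of solutions by Bessel capacities on the boundary, which are tied to the power nonlinearity and to the smoothness of $\partial D$. In Lipschitz domains, Marcus and V\'eron \cite{MV11} treat powers under a subcriticality assumption.

The closest earlier work is that of Ancona and Marcus \cite{AM}. In Lipschitz domains, and for a class of general nonlinearities, they show that a positive solution dominates some positive moderate solution. Theorem \ref{main} says that the moderate minorants exhaust the solution. To our knowledge, it is new for powers in Lipschitz domains, and it is new for general $\psi$ even in a ball.

The proof has two parts. Let $v$ be the supremum of the moderate minorants of $u$. We first show that, along the first line of $u$, the ratio $v/u$ can only tend to $0$ or to $1$. We then exclude $0$ by using the law of the endpoint of the first line as boundary data.

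Several ingredients are borrowed. Viewing $u$ as $\varphi(u)$-harmonic in order to apply Ancona's theorem, and then using its Martin measure as data for the Laplacian, comes from \cite{Ma} and \cite{AM}. The first path to reach a set serves as a test measure in \cite{BPP} and, for the Brownian snake, in \cite{LG94}. The proof of Lemma \ref{test}(3) is a simple form of Wolff's inequality \cite{HW}. What replaces the capacitary estimates is Lemma \ref{energy}, combined with the zero-one law of Proposition \ref{zeroone}.

\begin{remark}
We do not settle the problem for every $\psi$ considered in \cite{Dy02}. Hypothesis (S) excludes barely superlinear functions such as $s\log^p(1+s)$, for which Lemma \ref{KO} fails. We also make no claim about domains that are not Lipschitz.
\end{remark}

\subsection{Organization}
Section \ref{firstSection} studies the first line of a solution by martingale arguments, which do not use the regularity of $\partial D$. Section \ref{boundarySection} describes how a first line approaches a Lipschitz boundary. In Section \ref{mainSection} we construct large moderate minorants and prove Theorem \ref{main}. Corollaries \ref{trace} and \ref{isolated} are proved in Section \ref{traceSection}.

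\section{The first line of descent of a solution}\label{firstSection}
In this section we reduce Theorem \ref{main} to the positivity of a limit along the first line, and we obtain the integral bound that will later give this positivity. We begin with a form of the Keller--Osserman estimate \cite{Ke,Os}.

\begin{lemma}\label{KO}
There is $a>0$, depending only on $D$ and $\psi$, such that $\varphi(u)\leq a\delta^{-2}$ for every solution $u$.
\end{lemma}
\begin{proof}
Since $D$ is bounded, we only need to consider points $x$ where $s=u(x)\geq s_0$. For $R<\delta(x)$, define on $B(x,R)$
\[
b(y)=s\,\big(1-|y-x|^2/R^2\big)^{-2/(q-1)}.
\]
Differentiation gives $\Delta b\leq C_0R^{-2}s^{1-q}b^q$, where $C_0$ depends only on $d$ and $q$. Since $b\geq s\geq s_0$, Hypothesis (S) gives $\psi(b)\geq\varphi(s)s^{1-q}b^q$.

Suppose that $R^2\varphi(s)>C_0$, so that $\Delta b<\psi(b)$. The function $u-b$ vanishes at $x$ and tends to $-\infty$ on $\partial B(x,R)$. At a point where it is maximal, we have $u\geq b$ and $\Delta u\leq\Delta b<\psi(b)\leq\psi(u)$, which is absurd. Hence $R^2\varphi(s)\leq C_0$, and we let $R\uparrow\delta(x)$.
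\end{proof}

From now on $a$ has this value. We fix a positive solution $u$ and set
\[
V=\varphi(u)\qquad\text{and}\qquad A_t=\int_0^tV(X_s)\,ds.
\]
Then $V$ is a potential and $u$ is $V$-harmonic. Let $v$ be the supremum of the moderate solutions lying below $u$.

\begin{lemma}\label{envelope}
The function $v$ is a $\sigma$-moderate solution. If $w\leq u$ is a subsolution with a harmonic majorant, then $w\leq v$.
\end{lemma}
\begin{proof}
For $w$ as in the statement, $[w]$ is a moderate solution below $u$, whence $w\leq v$. Applying this construction to $w=z\vee z'$ shows that the moderate solutions below $u$ form an upward directed family. They are continuous, so Lindel\"of's property provides a nondecreasing sequence of them with limit $v$. Since $v\leq u$, interior elliptic estimates show that $v$ is a solution.
\end{proof}

For any solution $z\leq u$ we have $\Delta z\leq Vz$. Hence, under $\p^u_x$, the limit
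\[
\rho(z)=\lim_{t\uparrow\zeta}(z/u)(X_t)\in[0,1]
\]
exists, is invariant, and satisfies
\begin{equation}\label{super}
z(x)\geq u(x)\,\E^u_x(\rho(z)).
\end{equation}
So Theorem \ref{main} amounts to proving that $\rho(v)=1$ almost surely.

\begin{proposition}\label{zeroone}
Under $\p^u_x$, we have $\rho(v)\in\{0,1\}$ almost surely.
\end{proposition}
\begin{proof}
For a solution $z\leq u$, the process
\[
M^z_t=(z/u)(X_t)\exp\Big(\int_0^t\big(V-\varphi(z)\big)(X_s)\,ds\Big)
\]
is a nonnegative local martingale, and so is $e^{A_t}/u(X_t)$. Both have finite limits as $t\uparrow\zeta$. Also, $u(X_t)$ has a limit in $(0,\infty]$, because $1/u(X_t)$ is a nonnegative local supermartingale.

We first show that $A_\zeta<\infty$ on the event $\{0<\rho(v)<1\}$. If $u(X_t)$ has a finite limit, this follows from the convergence of $e^{A_t}/u(X_t)$. Otherwise $v(X_t)\to\infty$, and there is a random $\gamma<1$ such that $s_0\leq v\leq\gamma u$ along the end of the path. There, Hypothesis (S) gives $V-\varphi(v)\geq(1-\gamma^{q-1})V$. The convergence of $M^v$ and $\rho(v)>0$ imply that $V-\varphi(v)$ is integrable along the path. Hence so is $V$.

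Now let $z_j\uparrow v$ be moderate solutions and set $\rho^*=\sup_j\rho(z_j)$. Stop $M^{z_j}$ when $A$ reaches $1$. The stopped process is a martingale bounded by $e$, so
\[
(z_j/u)(x)\leq e\,\E^u_x(\rho(z_j))+e\,\p^u_x(A_\zeta\geq1).
\]
Let $j\to\infty$ and evaluate at $x=X_{\tau_n}$. For $n\geq l$, the Markov property gives
\[
(v/u)(X_{\tau_n})\leq e\,\E^u_{X_{\tau_n}}(\rho^*)+e\,\p^u\big(A_\zeta-A_{\tau_l}\geq1\,\big|\,\mathcal F_{\tau_n}\big).
\]
Letting $n\to\infty$ and then $l\to\infty$, we get $\rho(v)\leq e\rho^*$ on $\{A_\zeta<\infty\}$. Therefore $\rho^*>0$ on $\{0<\rho(v)<1\}$.

Finally, for $N\geq1$ let
\[
w(x)=u(x)\,\E^u_x\big(1\wedge N\rho(z_j)\big).
\]
This function is $V$-harmonic and $w\leq u$, so $\Delta w=Vw\geq\psi(w)$. By \eqref{super} we have $w\leq Nz_j$, so $w$ has a harmonic majorant. Lemma \ref{envelope} gives $w\leq v$. Letting $N\to\infty$ and $j\to\infty$ yields $(v/u)(x)\geq\p^u_x(\rho^*>0)$ for every $x$. By \eqref{levy}, $\rho(v)=1$ on $\{\rho^*>0\}$. The event $\{0<\rho(v)<1\}$ is therefore null.
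\end{proof}

Fix $x_0\in D$ and define, for $x\neq x_0$,
\begin{equation}\label{theta}
\theta(x)=\frac{G^V(x_0,x)}{G(x_0,x)}\in(0,1].
\end{equation}
In terms of the skeleton, $\theta(x)$ is the probability that nothing prolific is attached to the left of a path from $x_0$ to $x$. The integral $G\psi(u)$ is infinite unless $u$ is moderate, but the weight $\theta^q$ always makes it finite.

\begin{lemma}\label{energy}
For every $x_0\in D$,
\[
\int_DG(x_0,x)\,\theta(x)^q\,\psi(u(x))\,dx\leq\frac{u(x_0)}{q-1}.
\]
\end{lemma}
\begin{proof}
By the Feynman--Kac formula, $G^{pV}(x_0,x)/G(x_0,x)$ is, for every $p>0$, the mean of $\exp(-p\int V(X_t)\,dt)$ for Brownian motion in $D$ started at $x_0$ and conditioned to end at $x$. Jensen's inequality then gives $G(x_0,x)\theta(x)^q\leq G^{qV}(x_0,x)$. Since $\psi(u)=Vu$, the integral is at most
\[
\E_{x_0}\Big(\int_0^\zeta e^{-qA_t}V(X_t)u(X_t)\,dt\Big)
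=u(x_0)\,\E^u_{x_0}\Big(\int_0^\zeta e^{-(q-1)A_t}\,dA_t\Big)\leq\frac{u(x_0)}{q-1}.\qedhere
\]
\end{proof}

\section{The first line near a Lipschitz boundary}\label{boundarySection}
This section is linear. We show that a first line ending at $\xi$ visits the balls $Q(\xi,r)$ along any sequence of scales. We then find scales at which a $W$-harmonic function comes mostly from the nearby part of the boundary. Throughout, $W$ is an arbitrary potential. The first lemma records two standard consequences of Ancona's theorem.

\begin{lemma}\label{kernel}
Let $\xi\in\partial D$ and let $r$ be small.
\begin{enumerate}
\item If $k$ is positive and $W$-harmonic in $D\cap B(\xi,Mr)$ and vanishes continuously on $\partial D\cap B(\xi,Mr)$, then $k(x)\leq C(\delta(x)/r)^\alpha k(\xi_r)$ for $x\in D\cap B(\xi,r)$.
\item If $x\in D\setminus B(\xi,2r)$, then $K^W(x,\xi)\asymp r^{d-2}\,G^W(x,\xi_r)\,K^W(\xi_r,\xi)$.
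\end{enumerate}
\end{lemma}
\begin{proof}
(1) The point $y=\xi_{2Mr/\kappa}$ lies outside $B(\xi,2Mr)$. By Ancona's theorem, $k(x)/k(\xi_r)\asymp G^W(x,y)/G^W(\xi_r,y)$. Now apply \eqref{G1} and \eqref{G2}.

(2) Both sides are $W$-harmonic in $x$ outside $\overline B(\xi,r)$ and vanish on $\partial D\setminus\{\xi\}$. By the maximum principle, it is enough to compare them when $|x-\xi|=2r$. At any point $x$ with $|x-\xi|\leq3r$, $|x-\xi_r|\geq r/2$ and $\delta(x)\geq\kappa r/(4M)$, the comparison follows from Harnack's inequality, \eqref{G1} and \eqref{G2}.

If instead $|x-\xi|=2r$ and $\delta(x)<r/(4M)$, let $\eta$ be a boundary point closest to $x$. The ball $B(\eta,r/2)$ contains neither $\xi$ nor $\xi_r$. By Ancona's theorem, the ratio of the two sides at $x$ is comparable to their ratio at $\eta_{r/(2M)}$, and this point is of the previous kind.
\end{proof}

\begin{lemma}\label{visits}
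Let $\xi\in\partial D$ and let $r_j\downarrow0$. Under $\p^{W,\xi}_x$, the path almost surely visits $Q(\xi,r_j)$ for infinitely many $j$.
\end{lemma}
\begin{proof}
Let $T$ be the hitting time of $Q(\xi,r)$, and suppose that $|x-\xi|\geq2r$. Put
\[
p=\E_x\Big(\exp\Big(-\int_0^TW(X_t)\,dt\Big);\,T<\zeta\Big).
\]
By \eqref{G1}, $G^W(\cdot,\xi_r)\leq Cr^{2-d}$ on $\partial Q(\xi,r)$. The strong Markov property gives $G^W(x,\xi_r)\leq Cr^{2-d}p$. Harnack's inequality and Lemma \ref{kernel}(2) then yield
\[
\p^{W,\xi}_x(T<\zeta)\geq c\,p\,\frac{K^W(\xi_r,\xi)}{K^W(x,\xi)}\geq c.
\]
So the event in the statement has probability at least $c$ from every starting point. It is invariant, because a compact subset of $D$ meets only finitely many of the balls. By \eqref{levy}, it has probability $1$.
\end{proof}

Fix $L\geq M$ so large that $CL^{-\alpha}\leq1/4$, where $C$ is the constant of Lemma \ref{kernel}(1). A \defin{scale} is a small number of the form $L^{-j}$ with $j$ an integer. For a positive $W$-harmonic function $k$ with Martin measure $\nu$, and a scale $r$, let
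\[
k^\flat(\xi,r)=\int_{B(\xi,L^2r)}K^W(\xi_r,\eta)\,\nu(d\eta).
\]
This is the part of $k(\xi_r)$ that comes from the boundary near $\xi$.

\begin{definition}
The pair $(\xi,r)$ is a \defin{peak} of $k$ if $k(\xi_r)\leq2k^\flat(\xi,r)$.
\end{definition}

\begin{lemma}\label{peaks}
If $(\xi,r)$ is not a peak of $k$, then $k(\xi_r)\leq k(\xi_{Lr})/2$. Moreover, for $\nu$-almost every $\xi$, we have $\liminf_{r\to0}k(\xi_r)>0$, and $(\xi,r)$ is a peak of $k$ for infinitely many scales $r$.
\end{lemma}
\begin{proof}
Let $\eta\in\partial D\setminus B(\xi,L^2r)$. Lemma \ref{kernel}(1), applied to $K^W(\cdot,\eta)$ with radius $Lr$, gives $K^W(\xi_r,\eta)\leq K^W(\xi_{Lr},\eta)/4$. Integrating, we get
\[
k(\xi_r)\leq k^\flat(\xi,r)+k(\xi_{Lr})/4,
\]
which implies the first assertion.

The process $1/k(X_t)$ has a finite limit under $\p^k_o$. By \eqref{mixture}, the same is true under $\p^{W,\xi}_o$ for $\nu$-almost every $\xi$. Fix such a $\xi$. If $k(\xi_{r_j})\to0$ along some sequence $r_j\downarrow0$, then Harnack's inequality and Lemma \ref{visits} make $1/k(X_t)$ unbounded as $t\uparrow\zeta$, a contradiction. So the lower limit is positive. If there were only finitely many peaks, the first assertion would force $k(\xi_r)\to0$ along the scales.
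\end{proof}

\section{Moderate minorants built from the first line}\label{mainSection}
We return to the solution $u$ and to the supremum $v$ of its moderate minorants. Let $\nu$ be the Martin measure of $u$ as a $V$-harmonic function. The goal of this section is the following estimate, from which Theorem \ref{main} follows quickly.

\begin{proposition}\label{key}
There are constants $c,C>0$ such that, if $r$ is a small enough scale and $(\omega,r)$ is a peak of $u$, then
\[
v(\omega_r)\geq c\,u(\omega_r)-Cr^2.
\]
\end{proposition}

\subsection{The harmonic function with the same endpoint as the first line}
Fix a peak $(\omega,r)$ of $u$. Set $x_0=\omega_r$, and let $\theta$ be given by \eqref{theta} for this point. Define
\[
\mu(d\eta)=\one_{B(\omega,L^2r)}(\eta)\,\frac{K^V(x_0,\eta)}{K(x_0,\eta)}\,\nu(d\eta)
\qquad\text{and}\qquad h=\int K(\cdot,\eta)\,\mu(d\eta).
\]
By \eqref{mixture}, the first line of the harmonic function $h$, started at $x_0$, has the same endpoint law as the first line of $u$ conditioned to end in $B(\omega,L^2r)$. Since $h(x_0)=u^\flat(\omega,r)$, we have
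\begin{equation}\label{mass}
u(x_0)/2\leq h(x_0)\leq u(x_0).
\end{equation}

\begin{lemma}\label{test}
There are constants $\lambda\in(0,1)$, $\Lambda>1$ and $\eps_0>0$, independent of $(\omega,r)$, with the following properties when $r$ is small enough. Write $\Omega=D\cap B(\omega,\Lambda r)$.
\begin{enumerate}
\item If $(\xi,t)$ is a peak of $h$ and $t\leq\lambda r$, then $h\leq C\theta u$ on $Q(\xi,t)$.
\item We have $h\leq h(x_0)/4$ on $D\setminus\Omega$.
\item For $0<\eps\leq\eps_0$,
\[
\int_\Omega G(x_0,y)\,\psi(\eps h(y))\,dy\leq C\eps^qu(x_0)+Cr^2.
\]
\end{enumerate}
\end{lemma}
We postpone the proof to Subsection \ref{pending}.

\begin{proof}[Proof of Proposition \ref{key}]
For $\eps\leq\eps_0$, define on $D$
\[
P=\int_\Omega G(\cdot,y)\,\psi(\eps h(y))\,dy\qquad\text{and}\qquad F=\eps h-\eps h(x_0)/4-P.
\]
The function $P$ is finite at $x_0$ by Lemma \ref{test}(3), and its density is locally bounded. Hence $P$ is finite and continuous, and $\Delta F=\one_\Omega\,\psi(\eps h)$. By Lemma \ref{test}(2), the set $\{F>0\}$ is contained in $\Omega$. Since $F\leq\eps h$, Kato's inequality gives
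\[
\Delta F_+\geq\one_{\{F>0\}}\psi(\eps h)\geq\psi(F_+)
\qquad\text{and}\qquad
\Delta(F-u)_+\geq\one_{\{F>u\}}\big(\psi(\eps h)-\psi(u)\big)\geq0.
\]
Thus $F_+$ is a subsolution with harmonic majorant $\eps h$, and $(F-u)_+$ is subharmonic.

We claim that $F\leq u$ if $\eps$ is below a constant. Under $\p^h_x$, the process $N_t=((F-u)_+/h)(X_t)$ is a bounded submartingale, so it converges as $t\uparrow\zeta$. By Lemma \ref{peaks}, for $\mu$-almost every $\xi$ there are infinitely many scales $s\leq\lambda r$ such that $(\xi,s)$ is a peak of $h$. On the corresponding balls $Q(\xi,s)$, Lemma \ref{test}(1) and $\theta\leq1$ give $F\leq\eps h\leq C\eps u\leq u$, provided that $C\eps\leq1$. By Lemma \ref{visits} and \eqref{mixture}, $N$ almost surely vanishes at times arbitrarily close to $\zeta$. Its limit is therefore $0$, and so $N_0=0$. As $x$ is arbitrary, the claim is proved.

Lemma \ref{envelope} now gives $F_+\leq v$. By \eqref{mass} and Lemma \ref{test}(3),
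\[
v(x_0)\geq\tfrac34\eps h(x_0)-P(x_0)\geq\big(\tfrac38\eps-C\eps^q\big)u(x_0)-Cr^2.
\]
Since $q>1$, we conclude by fixing $\eps$ small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $u$ is positive. By Lemma \ref{peaks}, for $\nu$-almost every $\xi$ there are scales $r_j\downarrow0$ such that $(\xi,r_j)$ is a peak of $u$ and $\inf_ju(\xi_{r_j})>0$. Proposition \ref{key} gives $v(\xi_{r_j})\geq c\,u(\xi_{r_j})$ for all large $j$.

In particular $v$ is positive. It satisfies Harnack's inequality, because $\varphi(v)$ is a potential. Hence $v/u\geq c$ on $Q(\xi,r_j)$ for all large $j$. Lemma \ref{visits} and \eqref{mixture} then show that $\rho(v)\geq c$ almost surely under $\p^u_x$.

By Proposition \ref{zeroone}, $\rho(v)=1$ almost surely, and \eqref{super} gives $v\geq u$. So $u=v$, which is $\sigma$-moderate by Lemma \ref{envelope}.
\end{proof}

\subsection{Estimates on the harmonic function}\label{pending}
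It remains to establish the three properties of $h$.

\begin{proof}[Proof of Lemma \ref{test}]
We take $\lambda$ to be a negative power of $L$, so that $\lambda r$ is a scale. It is chosen small enough for the following to hold. Since $\delta(x_0)\geq\kappa r$, the point $x_0$ stays outside all the balls and Harnack chains used below that lie within distance $C\lambda r$ of $\partial D$. The constants in these distances do not depend on $\lambda$.

(1) Let $t\leq\lambda r$ and $\eta\in\partial D\cap B(\xi,L^2t)$. Apply Lemma \ref{kernel}(2) at $\eta$ with radius $t$, and use Harnack's inequality to replace $\eta_t$ by $\xi_t$. For $W=0$ and for $W=V$, this gives
\[
K^W(x_0,\eta)\asymp t^{d-2}\,G^W(x_0,\xi_t)\,K^W(\xi_t,\eta).
\]
Dividing one relation by the other,
\[
K(\xi_t,\eta)\,\frac{K^V(x_0,\eta)}{K(x_0,\eta)}\asymp\theta(\xi_t)\,K^V(\xi_t,\eta).
\]
Integration against $\nu$ yields $h^\flat(\xi,t)\leq C\theta(\xi_t)u(\xi_t)$. If $(\xi,t)$ is a peak of $h$, the same bound holds for $h(\xi_t)$. It extends to $Q(\xi,t)$ by Harnack's inequality for $h$, $u$, $G(x_0,\cdot)$ and $G^V(x_0,\cdot)$.

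(2) Let $\Lambda\geq2(L^2+2)$, $x\in D\setminus B(\omega,\Lambda r)$ and $\eta\in\partial D\cap B(\omega,L^2r)$. Then $|x-\eta_r|\geq\Lambda r/2$. By Lemma \ref{kernel}(2), \eqref{G1} and Harnack's inequality,
\[
K(x,\eta)\leq Cr^{d-2}G(x,\eta_r)K(\eta_r,\eta)\leq C\Lambda^{-\alpha}K(x_0,\eta),
\]
with $C$ independent of $\Lambda$. Integrate against $\mu$ and fix $\Lambda$ large enough. From here on, constants may depend on $\lambda$ and $\Lambda$.

(3) Let
\[
U=\{x\in D\cap B(\omega,2\Lambda r):\delta(x)\leq2\lambda r\}.
\]
We first prove that, for every $y\in\Omega$,
\begin{equation}\label{pointwise}
\psi(\eps h(y))\leq\psi\big(C\eps u(x_0)\big)+C\int_U\psi\big(C\eps\,\theta(x)u(x)\big)\,\one_{\{|x-y|\leq6\delta(x)/\kappa\}}\,\frac{dx}{\delta(x)^d}.
\end{equation}
If $\delta(y)>\lambda r$, then Harnack's inequality and \eqref{mass} give $h(y)\leq Cu(x_0)$, and \eqref{pointwise} holds.

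Otherwise, let $\xi$ be a boundary point closest to $y$, and let $t$ be the smallest scale with $t\geq\delta(y)$. Then $t\leq\lambda r$ and $h(y)\leq Ch(\xi_t)$. Consider the scales $t,Lt,\dots,\lambda r$. If none of them gives a peak of $h$ at $\xi$, then Lemma \ref{peaks} and Harnack's inequality give
\[
h(\xi_t)\leq h(\xi_{L\lambda r})\leq Ch(x_0)\leq Cu(x_0),
\]
and \eqref{pointwise} holds again.

In the remaining case, let $s$ be the smallest of these scales for which $(\xi,s)$ is a peak of $h$. Lemma \ref{peaks} gives $h(\xi_t)\leq h(\xi_s)$. By Harnack's inequality and part (1),
\[
h(y)\leq C\theta(x)u(x)\qquad\text{for all }x\in Q(\xi,s).
\]
Every such $x$ satisfies $\kappa s/2\leq\delta(x)\leq3s/2$ and $|x-y|\leq3s\leq6\delta(x)/\kappa$, and it belongs to $U$. Averaging over $Q(\xi,s)$, whose volume is comparable to $\delta(x)^d$, completes the proof of \eqref{pointwise}.

Next, let $x\in U$ and let $y\in D$ satisfy $|x-y|\leq6\delta(x)/\kappa$. Apply Lemma \ref{kernel}(1) to $G(x_0,\cdot)$, at a boundary point closest to $x$ and with radius $8\delta(x)/\kappa$. Together with Harnack's inequality, it gives $G(x_0,y)\leq CG(x_0,x)$. Hence
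\[
\int_DG(x_0,y)\,\one_{\{|x-y|\leq6\delta(x)/\kappa\}}\,dy\leq C\delta(x)^d\,G(x_0,x).
\]
Multiply \eqref{pointwise} by $G(x_0,y)$ and integrate over $\Omega$. By Fubini's theorem and \eqref{G3},
\[
\int_\Omega G(x_0,y)\psi(\eps h(y))\,dy\leq Cr^2\psi\big(C\eps u(x_0)\big)+C\int_UG(x_0,x)\,\psi\big(C\eps\,\theta(x)u(x)\big)\,dx.
\]
Choose $\eps_0$ so that $C\eps_0\leq1$ inside $\psi$. By \eqref{scaling}, and \eqref{G3} once more, the right-hand side is at most
\[
Cr^2\psi(s_0)+C\eps^qr^2\psi(u(x_0))+C\eps^q\int_DG(x_0,x)\theta(x)^q\psi(u(x))\,dx.
\]
Lemma \ref{KO} gives $r^2\psi(u(x_0))\leq a\kappa^{-2}u(x_0)$, and Lemma \ref{energy} bounds the last integral by $u(x_0)/(q-1)$. This proves (3).
\end{proof}

\section{Fine traces and isolated singularities}\label{traceSection}
We now deduce the two corollaries. The argument for Corollary \ref{trace} is in the spirit of \cite{DK}. We give it in full because our hypotheses on $D$ and $\psi$ differ from theirs.

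Let $z$ be a positive moderate solution, $\mu=\tr z$ and $h=z+G\psi(z)$. We use the Fatou--Na\"im--Doob theorem \cite{Do} in the following form. For $\mu$-almost every $\xi$, almost surely under $\p^{0,\xi}_o$, the ratio of a Green potential to $h$ tends to $0$. The ratio to $h$ of a positive harmonic function with Martin measure $\mu'$ tends to $(d\mu'/d\mu)(\xi)$, the density of the absolutely continuous part of $\mu'$. Consequently, for every moderate solution $z'$,
\begin{equation}\label{fatou}
(z'/h)(X_t)\to\frac{d\tr z'}{d\mu}(\xi),\qquad\text{and in particular}\qquad(z/h)(X_t)\to1.
\end{equation}

Under $\p^h_o$, the process $(z/h)(X_t)$ is a bounded submartingale with compensator $\int(\varphi(z)z/h)(X_t)\,dt$. The compensator is almost surely finite, so \eqref{fatou} gives
\begin{equation}\label{finite}
\int_0^\zeta\varphi(z(X_t))\,dt<\infty\qquad\p^h_o\text{-almost surely.}
\end{equation}
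Moreover, $(z/h)(X_t)\exp(-\int_0^t\varphi(z(X_s))\,ds)$ is a bounded martingale. By \eqref{fatou} and \eqref{mixture},
\begin{equation}\label{FK}
z(o)=\int\beta_z\,d\mu.
\end{equation}

\begin{proof}[Proof of Corollary \ref{trace}]
If $z\leq u$ is moderate, then $\beta_u\leq\beta_z$, and \eqref{FK} gives $\int\beta_u\,d\tr z\leq u(o)$. The moderate solutions below $u$ are upward directed. We can therefore choose a nondecreasing sequence $z_j$ among them along which $\int\beta_u\,d\tr z_j$ tends to its supremum.

For any moderate $z\leq u$, the trace of $[z\vee z_j]$ dominates both $\tr z$ and $\tr z_j$. The maximality of the sequence then forces $\tr z\leq\lim_j\tr z_j$ on $\{\beta_u>0\}$. Hence
\begin{equation}\label{limit}
m_u=\lim_j\tr z_j\quad\text{on }\partial D\setminus\Gamma_u.
\end{equation}
This is a measure, and it is $\sigma$-finite because $\int\beta_u\,dm_u\leq u(o)$.

If $u\leq u'$, the two stated conditions follow from the definitions. Conversely, assume that they hold. By Theorem \ref{main}, it suffices to show that $z\leq u'$ for every positive moderate solution $z\leq u$. Let $\mu$ and $h$ be associated with $z$ as above. The function $(z-u')_+$ is subharmonic and lies below $h$. So $((z-u')_+/h)(X_t)$ is a bounded submartingale under $\p^h_x$. We show that its limit $N$ vanishes almost surely, which gives $z\leq u'$. Since $N$ is invariant, we may take $x=o$ and, by \eqref{mixture}, work under $\p^{0,\xi}_o$ for $\mu$-almost every $\xi$.

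Suppose that $\xi\in\Gamma_{u'}$. On $\{N>0\}$ we have $u'<z$ along the end of the path, so $\varphi(u')$ is integrable along it by \eqref{finite}. This has probability $0$, because $\beta_{u'}(\xi)=0$.

On $\partial D\setminus\Gamma_{u'}$ we have $\mu\leq m_u\leq m_{u'}$. By \eqref{limit}, there are moderate solutions $z'_j\leq u'$ whose traces increase to $m_{u'}$ on this set. Hence $\sup_j(d\tr z'_j/d\mu)(\xi)\geq1$ for $\mu$-almost every $\xi\notin\Gamma_{u'}$. By \eqref{fatou}, the lower limit of $(u'/h)(X_t)$ is at least $1$, and again $N=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{isolated}]
Let $u$ be a positive solution vanishing continuously on $\partial D\setminus\{\xi\}$. Let $z\leq u$ be a positive moderate solution, with $\mu$ and $h$ as above. By Lemmas \ref{visits} and \ref{peaks}, Harnack's inequality and \eqref{fatou}, $z$ does not tend to $0$ at $\eta$ for $\mu$-almost every $\eta$. Hence $\mu$ is concentrated at $\xi$.

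Write $z_k$ for a moderate solution whose trace is a mass $k$ at $\xi$. If $k\leq k'$, then $(z_k-z_{k'})_+$ is subharmonic and lies below the Green potential $G\psi(z_{k'})$, so it vanishes. Thus $z_k$ is unique when it exists, and it increases with $k$.

By Theorem \ref{main}, $u=\lim z_{k_j}$ for a nondecreasing sequence $k_j$. If this sequence is bounded, then $u\leq(\sup_jk_j)K(\cdot,\xi)$, so $u$ is moderate and is one of the $z_k$. Otherwise $u$ is the supremum of all the $z_k$.
\end{proof}

\end{document}
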